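\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\CP{{\mathbb{CP}}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\ft{{\mathfrak t}}
\def\xt{\widetilde{x}}
\def\Gt{\widetilde{G}}
\def\ch{\operatorname{ch}}

\begin{document}
\title{Hamiltonian torus actions with minimal even Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a torus of dimension at least three act effectively, with a moment map, on a compact symplectic manifold $M$ of dimension $2n$ whose even Betti numbers all equal $1$. We assume nothing about the fixed point set or the isotropy groups. We show that the odd Betti numbers of $M$ vanish. We also show that, modulo torsion, the integral cohomology ring, the total Chern class and the weights at all the fixed components are those of a linear action on $\CP^n$, or on $\Gt_2(\R^{n+2})$ with $n$ odd. For these actions this answers a question of Tolman in every dimension, up to possible torsion in one fixed component. The bound three is sharp.
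\end{abstract}

\maketitle

\section{Introduction}

Let a torus $T$ act on a compact connected $2n$-dimensional symplectic manifold $(M,\omega)$ with moment map $\phi\colon M\to\ft^*$. The powers of $[\omega]$ show that $b_{2i}(M)\geq 1$ for $0\leq i\leq n$. When all these numbers equal $1$, we say that $M$ has {\bf minimal even Betti numbers}. For an action with isolated fixed points, this means that there are exactly $n+1$ of them. The projective space $\CP^n$ and, for odd $n$, the quadric $\Gt_2(\R^{n+2})$ are examples; see Examples~\ref{exP} and \ref{exQ}. The only other examples known to us have dimension $6$ or $10$.

As a symplectic counterpart of Petrie's conjecture \cite{P}, Tolman asked the following \cite{T}.

\begin{question}
Suppose that $M$ has minimal even Betti numbers and a nontrivial Hamiltonian circle action. Must the groups $H^j(M;\Z)$ be those of $\CP^n$? Does the ring $H^*(M;\Z)$ determine $c(M)$?
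\end{question}

Li and Tolman \cite{LT} also asked for a list of the possible rings, and whether the representations at the fixed points are always standard. In this paper we address these questions in all dimensions, when the acting torus has dimension at least three.

Since $b_2(M)=1$, we may rescale $\omega$ so that $x=[\omega]$ is a primitive integral class. We do so throughout.

\begin{theorem}\label{main}
Let $(M,\omega)$ be a compact connected $2n$-dimensional symplectic manifold with minimal even Betti numbers. Let a torus $T$ with $\dim T\geq 3$ act effectively on $M$ with moment map $\phi$. Then the odd Betti numbers of $M$ vanish, and one of the following holds modulo torsion.
\begin{enumerate}
\item[(A)] $H^*(M;\Z)=\Z[x]/(x^{n+1})$ and $c(M)=(1+x)^{n+1}$.
\item[(B)] $n$ is odd, $H^*(M;\Z)=\Z[x,y]/\big(x^{\frac{n+1}{2}}-2y,\,y^2\big)$, and $c(M)=\frac{(1+x)^{n+2}}{1+2x}$.
\end{enumerate}
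Moreover, $H^*(M;\Z)$ has no torsion, except possibly when a fixed component of dimension at least $4$ is mapped to a center of symmetry of the polytope $\phi(M)$.
\end{theorem}

The fixed point data are also standard. Let $\cP=\phi(M^T)$. Each $a\in\cP$ is the image of exactly one fixed component $F_a$ (Lemma~\ref{flats}), and we put $m_a=\frac12\dim F_a+1$. Let $\xt$ be the equivariant extension of $x$ defined by $\phi$.

\begin{theorem}\label{data}
Under the assumptions of Theorem~\ref{main}, the following hold, with Chern classes taken in real cohomology.
\begin{enumerate}
\item In case {\rm (A)}, the nonzero weights at $F_a$ are the vectors $b-a$, for $b\in\cP\smallsetminus\{a\}$, each repeated $m_b$ times. Moreover,
$$c^T(M)=\prod_{b\in\cP}(1+\xt+b)^{m_b}.$$
\item In case {\rm (B)}, $\phi$ can be translated so that $\cP=-\cP$ and $m_a=m_{-a}$. The weights are then as in $(1)$, except that for $a\neq0$ one copy of $-2a$ is replaced by $-a$. Moreover,
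$$c^T(M)=\frac{1+\xt}{1+2\xt}\prod_{b\in\cP}(1+\xt+b)^{m_b}.$$
\end{enumerate}
\end{theorem}

For projective varieties, we obtain the isomorphism type.

\begin{corollary}\label{alg}
Let $X$ be a smooth complex projective variety with minimal even Betti numbers. If $(\C^*)^3$ acts algebraically and effectively on $X$, then $X$ is a projective space or an odd dimensional quadric.
\end{corollary}

The bound $\dim T\geq 3$ cannot be lowered. A $10$-dimensional coadjoint orbit of $G_2$ has minimal even Betti numbers and an effective Hamiltonian $T^2$-action, and its first Chern class is $3x$ (see \cite{Mo, L2}). We do not settle the Question for tori of dimension one or two. Nor do we decide whether the torsion allowed in Theorem~\ref{main} can occur.

\smallskip

Let us recall the earlier work. For circle actions, the Question has a positive answer in dimension $6$ \cite{T}, where two further examples occur \cite{M}. It also has a positive answer in dimension $8$ when the fixed points are isolated \cite{GS, JT}, and in any dimension when there are two fixed components \cite{LT}. When there are $n+1$ isolated fixed points, Hattori \cite{H} determined the weights assuming $c_1(M)=(n+1)x$ or $c_1(M)=nx$. Li \cite{L1} showed that each of these assumptions amounts to a condition on the largest weight, and recovered the ring and the Chern classes from that weight. Theorem~\ref{main} shows that one of the two assumptions always holds when the circle lies in a torus of dimension three.

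For torus actions, the closest published result is due to Morton \cite{Mo}. It treats GKM actions with $\dim T\geq\frac14\dim M$; in a GKM action the fixed points are isolated and the weights at each of them are pairwise independent. The theorem of Dessai and Wilking \cite{DW} on Petrie's conjecture also needs a torus whose dimension grows linearly with $\dim M$.

Without the GKM condition, a line in $\ft^*$ may contain many points of $\cP$. Over such a line lies a Hamiltonian $S^1$-manifold with minimal even Betti numbers, and these have not been classified. Our main observation is that this submanifold has standard weights when the line is an edge of a suitable plane section of $\cP$ (Proposition~\ref{edges}). To prove this, we carry one weight from the near end of the edge to the far end through a point on another edge. We then apply a version of Li's largest weight argument. When $\dim T\geq3$, there are enough plane sections to show that at most one direction at each vertex is not standard. That step uses the Sylvester--Gallai theorem and an extremal argument of the kind familiar from its proofs \cite{BM}. The divisibility inequality in Lemma~\ref{defect} is a one-sided form of conditions used by Petrie and Hattori.

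The paper is organized as follows. Section~\ref{prelim} contains the preliminaries. In Section~\ref{basic}, we describe the examples and compare the weights with the differences of the moment map values. In Section~\ref{largest}, we study lines and edges. Section~\ref{vertex} treats the weights at a vertex, and Section~\ref{all} determines all the weights. In Section~\ref{ring}, we find the Chern classes and the cohomology ring.

\section{Preliminaries}\label{prelim}

Symplectic manifolds are compact and connected, and cohomology has real coefficients unless stated otherwise. We write $\N=\{1,2,\dots\}$. Let $\Gamma\subset\ft^*$ be the lattice of characters of $T$. For $0\neq u\in\Gamma$, the subgroup $\ker u\subset T$ need not be connected, and $T/\ker u$ is a circle. Let $S=H^*(BT)$ be the polynomial ring generated by $\ft^*$.

Signs are chosen so that, near a fixed point, $\phi$ moves in the directions of the weights. The class $\xt\in H^2_T(M)$ then satisfies
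$$\xt|_F=x|_F-\phi(F)$$
for each fixed component $F$. By \cite{K}, each component of $\phi$ is a perfect Morse--Bott function, $H^*_T(M)\cong S\otimes H^*(M)$ as $S$-modules, and the restriction $H^*_T(M)\to H^*_T(M^T)$ is injective.

For a symplectic manifold $X$, put $m(X)=\frac12\dim X+1$.

\begin{lemma}\label{morse}
Let the circle act on $X$ with moment map $f$. Let $F$ be a fixed component, with negative normal bundle $N^-_F$ of complex rank $\lambda_F$.
\begin{enumerate}
\item If $\alpha\in H^*_{S^1}(X)$ vanishes on each fixed component $F'$ with $f(F')<f(F)$, then $\alpha|_F$ is a multiple of the equivariant Euler class of $N^-_F$.
\item $\lambda_F\leq\sum_{f(F')<f(F)}m(F')$.
\item $m(X)\leq\sum_{F'}m(F')$. If equality holds, then $f$ separates the fixed components, and $(2)$ is an equality for each $F$, for both $f$ and $-f$.
\item If $X$ has minimal even Betti numbers, then so does each fixed component, and equality holds in $(3)$.
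\end{enumerate}
\end{lemma}

\begin{proof}
For (1) see \cite[Section 2]{LT}, and for (2) see \cite[Lemma 3.1]{T}. Let $\lambda_F^+$ be the number of positive weights at $F$. Applying (2) to $f$ and $-f$, we get
$$m(X)=\lambda_F+m(F)+\lambda_F^+\leq m(F)+\sum_{f(F')\neq f(F)}m(F'),$$
which gives (3). Since $f$ is perfect and has even indices, the sum of the even Betti numbers of $X$ equals that of the fixed point set. The latter is at least $\sum m(F')$, and (4) follows.
\end{proof}

\begin{lemma}\label{cong}
Let $F$ and $F'$ be fixed components in the same component of $M^H$, where $H\subset T$ is a closed subgroup. Then the tangent representations at $F$ and $F'$ are isomorphic as representations of $H$. Moreover, $\phi(F')-\phi(F)$ lies in $\Gamma$ and is trivial on $H$.
\end{lemma}

\begin{proof}
The fibers of an equivariant vector bundle over a component of $M^H$ are isomorphic representations of $H$. Apply this to $TM$ and to an equivariant prequantum line bundle.
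\end{proof}

\section{Examples and basic results}\label{basic}

\begin{example}\label{exP}
Let $\cP\subset\Gamma$ be finite, and let $m_b\in\N$ satisfy $\sum_{b\in\cP} m_b=n+1$. Let $U=\bigoplus_b\C_b^{m_b}$, where $T$ acts on $\C_b$ with weight $b$. The fixed components of $\mathbb P(U)=\CP^n$ are the $\mathbb P(\C_a^{m_a})$. The weights and the Chern class are as in Theorem~\ref{data}(1).
\end{example}

\begin{example}\label{exQ}
Suppose in addition that $\cP=-\cP$, that $m_b=m_{-b}$, and that $n$ is odd. Then $U\oplus\C_0$ has an invariant nondegenerate quadratic form. It defines a quadric in $\mathbb P(U\oplus\C_0)$, which is $\Gt_2(\R^{n+2})$. The normal bundle of the quadric has equivariant Chern class $1+2\xt$. Hence the weights and the Chern class are as in Theorem~\ref{data}(2).
\end{example}

From now on, $M$ has minimal even Betti numbers and $T$ acts effectively. The polytope $\Delta=\phi(M)$ is the convex hull of $\cP$, and $\dim\Delta=\dim T$. A {\bf flat} is an affine subspace of $\ft^*$ spanned by points of $\cP$. By a {\bf line} or a {\bf plane} we mean a flat of dimension $1$ or $2$.

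\begin{lemma}\label{flats}
Each $a\in\cP$ is the image of a single fixed component $F_a$. Let $\Pi$ be a flat, and let $K\subset T$ be the subtorus whose Lie algebra annihilates the direction of $\Pi$. Then all the $F_a$ with $a\in\Pi$ lie in one component $M_\Pi$ of $M^K$, and $M_\Pi$ contains no other $F_a$. The manifold $M_\Pi$ has minimal even Betti numbers, and $m(M_\Pi)=\sum_{a\in\Pi}m_a$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{morse}(3) and (4) to a circle in $K$ with the same fixed point set as $K$. We see that the components of $M^K$ have minimal even Betti numbers, and that the moment map of $K$ separates them. This gives all the claims but the last. The last follows from Lemma~\ref{morse}(4) for a generic circle acting on $M_\Pi$.
\end{proof}

The weights of $M_\Pi$ at $F_a$ are the weights of $M$ which are parallel to $\Pi$.

Let $W_a$ be the multiset of nonzero weights at $F_a$. Let $V_a$ be the multiset of the vectors $b-a$, for $b\in\cP\smallsetminus\{a\}$, each repeated $m_b$ times. A {\bf ray at $a$} is an open half-line which starts at $a$ and meets $\cP$. A ray $\rho$ at $a$ is {\bf regular} if the elements of $W_a$ which point along $\rho$ coincide, as a multiset, with the elements of $V_a$ which point along $\rho$. Otherwise it is {\bf irregular}. A line is {\bf regular} if all the rays contained in it are regular.

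For $0\neq u\in\Gamma$ and a ray $\rho$ at $a$, put
$$\delta_a(u)=\#\{v\in V_a\mid v\in\N u\}-\#\{w\in W_a\mid w\in\N u\},$$
$$\xi_{a,\rho}=\sum_{v\in V_a\text{ along }\rho}v\ -\sum_{w\in W_a\text{ along }\rho}w.$$
For a flat $\Pi$ containing $a$, let $\xi_a^\Pi$ be the sum of $\xi_{a,\rho}$ over the rays $\rho\subset\Pi$.

\begin{lemma}\label{defect}
Let $a\in\cP$.
\begin{enumerate}
\item Each element of $W_a$ points along a ray at $a$. Along each ray, $W_a$ and $V_a$ have the same number of elements.
\item $\delta_a(u)\geq0$ for all $u$. In particular, each $w\in W_a$ equals $(b-a)/j$ for some $b\in\cP$ and $j\in\N$.
\item If $\rho$ is regular, then $\xi_{a,\rho}=0$. Otherwise $\xi_{a,\rho}$ is nonzero and points along $\rho$.
\item For each flat $\Pi$ of positive dimension, there is $\epsilon_\Pi\in\R$ such that $\xi_a^\Pi-\xi_b^\Pi=\epsilon_\Pi(b-a)$ for all $a,b\in\cP\cap\Pi$.
\end{enumerate}
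\end{lemma}

\begin{proof}
Lemma~\ref{morse}, applied to $M_\Lambda$ for each line $\Lambda$ through $a$, gives the second claim of (1). The first claim follows, since $W_a$ and $V_a$ both have $n+1-m_a$ elements.

For (2), let $C$ be the component of $M^{\ker u}$ which contains $F_a$. Its weights at $F_a$ are the weights in $\Z u$. By Lemma~\ref{cong}, its fixed components are among the $F_b$ with $b-a\in\Z u$. Now apply Lemma~\ref{morse}(2) to $C$. The last claim of (2) is the case $u=w$.

For (3), let $u$ be the primitive vector along $\rho$, and let $\varphi$ be Euler's function. Since $l=\sum_{j|l}\varphi(j)$, we have
$$\xi_{a,\rho}=\sum_{j\geq1}\varphi(j)\,\delta_a(ju)\,u.$$
The ray is regular exactly when all the $\delta_a(ju)$ vanish. So (3) follows from (2).

Finally, $c_1^T(M_\Pi)=k\xt+v$ for some $k\in\R$ and $v\in\ft^*$. Hence the weights of $M_\Pi$ at $F_a$ sum to $v-ka$. This gives (4), with $\epsilon_\Pi=m(M_\Pi)-k$.
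\end{proof}

\begin{lemma}\label{proj}
Let $a$ and $b$ be distinct points of $\cP$, and let $\Lambda$ be the line through them. Discard from $W_a$, $W_b$, $V_a$ and $V_b$ the elements parallel to $\Lambda$.
\begin{enumerate}
\item $W_a$ and $W_b$ have the same image, as multisets, in $\ft^*/\R(b-a)$. If $F_a$ and $F_b$ lie in one component of $M^{\ker(b-a)}$, then they have the same image in $\Gamma/\Z(b-a)$. The multisets $V_a$ and $V_b$ have the same image in both groups.
\item Let $H$ be an open half-plane bounded by $\Lambda$. Then $H$ contains an irregular ray at $a$ if and only if it contains an irregular ray at $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $F_a$ and $F_b$ lie in $M_\Lambda$, so (1) follows from Lemma~\ref{cong}. Choose $\pi\in\ft$ which vanishes on $b-a$ and is positive on the vectors pointing into $H$. By (1),
$$\sum_{\rho\subset H}\pi(\xi_{a,\rho})=\sum_{\rho\subset H}\pi(\xi_{b,\rho}).$$
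By Lemma~\ref{defect}(3), all the terms are nonnegative, and the positive terms are those of the irregular rays.
\end{proof}

For a symplectic submanifold $X\subset M$ with $\dim X\geq2j$, let $d_j(X)\in\N$ be the generator of the group $\langle x^j,H_{2j}(X;\Z)\rangle\subset\Z$. Then $d_1(M)=1$. If $Y\subset X$, then $d_j(X)$ divides $d_j(Y)$.

\begin{lemma}\label{degree}
Let $\Pi$ be a flat of positive dimension, and let $\pi\in\ft$ be a rational vector which separates the points of $\cP\cap\Pi$. Let $a$ and $b$ be the lowest and the second lowest of these points, and put $m=m_a$.
\begin{enumerate}
\item The weights at $F_b$ which point toward $a$ are $(a-b)/e_1,\dots,(a-b)/e_m$, with $e_i\in\N$, and $d_m(M_\Pi)=e_1\cdots e_m$.
\item If $m\geq2$, then $d_1(F_a)=d_1(M_\Pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form of the weights follows from Lemma~\ref{defect}. Let $M^-\subset M^+$ be the sublevel sets of $\pi\circ\phi$ in $M_\Pi$ just below and just above $F_b$. Then $M^-$ retracts equivariantly onto $F_a$, which has dimension $2m-2$. The index of $F_b$ is $2m$, and all the higher components have index at least $2m+2$. This gives (2). It also shows that
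$$H_{2m}(M_\Pi;\Z)\cong H_{2m}(M^+;\Z)\cong H_{2m}(M^+,M^-;\Z)\cong\Z.$$

The class $(\xt+a)^m$ vanishes on $M^-$. On $M^+$, it is therefore a constant $D$ times the image of the equivariant Thom class of $N^-_{F_b}$. Hence $d_m(M_\Pi)=|D|$. Restricting to a point of $F_b$, we get $(a-b)^m=D\prod_i(a-b)/e_i$. So $D=e_1\cdots e_m$.
\end{proof}

\section{The largest weight on a line, and the edges}\label{largest}

In this section, we show that one weight decides whether a line is regular. We then find that weight for the edges of the polytopes $\phi(M_\Pi)$. For isolated fixed points, the first result is essentially \cite[Theorems 1 and 2]{L1}.

\begin{proposition}\label{line}
Let $\Lambda$ be a line, and let $a_0,\dots,a_s$ be the points of $\cP\cap\Lambda$ in their order on $\Lambda$. The following are equivalent.
\begin{enumerate}
\item The ray at $a_0$ in $\Lambda$ is regular.
\item The weight $a_0-a_s$ has multiplicity $m_{a_0}$ at $F_{a_s}$.
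\item $\Lambda$ is regular.
\end{enumerate}
If these hold, then $F_{a_i}$ and $F_{a_j}$ lie in one component of $M^{\ker(a_i-a_j)}$ for all $i\neq j$, and $d_{m_{a_0}}(M_\Lambda)=1$.
\end{proposition}

\begin{proof}
Put $u=a_s-a_0$, $m=m_{a_0}$, $m'=m_{a_s}$ and $N=m(M_\Lambda)$. By Lemma~\ref{defect}(2), the weights of $M_\Lambda$ lie in $[0,1]u$ at $F_{a_0}$, and in $[-1,0]u$ at $F_{a_s}$.

Suppose that $u\in W_{a_0}$ or that $-u\in W_{a_s}$. The corresponding component $C$ of $M^{\ker u}$ is not fixed by $T$. By Lemma~\ref{cong}, its fixed components are $F_{a_0}$ and $F_{a_s}$. Computing $\dim C$ at both ends, we see that $u$ has multiplicity $m'$ at $F_{a_0}$ if and only if $-u$ has multiplicity $m$ at $F_{a_s}$. So (1) implies (2).

Assume (2). Then $M_\Lambda$ has $N-m-m'$ further nonzero weights at $F_{a_0}$. They have the form $\theta u$ with $0<\theta<1$. By Lemma~\ref{cong}, the further weights at $F_{a_s}$ are the corresponding vectors $(\theta-1)u$. Hence the sums of the weights of $M_\Lambda$ at the two ends differ by
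$$m'u+mu+(N-m-m')u=Nu.$$
The corresponding sums for $V_{a_0}$ and $V_{a_s}$ also differ by $Nu$. So $\xi^\Lambda_{a_0}=\xi^\Lambda_{a_s}$. By Lemma~\ref{defect}(3), the first of these vectors is a nonnegative multiple of $u$, and the second is a nonpositive multiple. Hence both vanish. By Lemma~\ref{defect}(4), $\xi^\Lambda_{a_i}=0$ for all $i$.

We now show by induction on $i$ that the rays at $a_i$ in $\Lambda$ are regular. This holds for $i=0$. Let $i>0$, and let $v\in\Gamma$ be a positive real multiple of $u$. Put $I=\{j\mid a_j-a_i\in\Z v\}$ and $l=\min I$. If $l=i$, then $\delta_{a_i}(-v)=0$ by Lemma~\ref{defect}(2).

Suppose that $l<i$, and let $C'$ be the component of $M^{\ker v}$ which contains $F_{a_l}$. The rays at $a_l$ in $\Lambda$ are regular, so $m(C')=\sum_{j\in I}m_{a_j}$. The fixed components of $C'$ are among the $F_{a_j}$ with $j\in I$. By Lemma~\ref{morse}(3), $C'$ contains all of them, and the number of its weights at $F_{a_i}$ which lie in $-\N v$ is $\sum_{j\in I,\,j<i}m_{a_j}$. So again $\delta_{a_i}(-v)=0$.

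Thus the ray from $a_i$ toward $a_0$ is regular. Since $\xi^\Lambda_{a_i}=0$, the opposite ray, if there is one, is regular too. This proves (3), which clearly implies (1).

Taking $v=a_i-a_j$ with $j<i$ above, we see that $F_{a_i}$ and $F_{a_j}$ both lie in $C'$. The last claim follows from Lemma~\ref{degree}(1).
\end{proof}

\begin{proposition}\label{edges}
Let $\Pi$ be a flat of dimension at least $2$, and let $a$ be a vertex of $\phi(M_\Pi)$. Assume that $d_{m_a}(M_\Pi)=1$. Then each edge of $\phi(M_\Pi)$ at $a$ spans a regular line.
\end{proposition}

\begin{proof}
For $b\in\cP\cap\Pi$ with $b\neq a$, let $\beta(b)$ be the multiplicity of $a-b$ in $W_b$.

Suppose that $a$ is the unique minimum of $\pi\in\ft$ on $\phi(M_\Pi)$. By Lemma~\ref{defect}(2), each weight $w$ of $M_\Pi$ at $F_b$ satisfies $\pi(w)\geq\pi(a-b)$, with equality only for $w=a-b$. So $\beta(b)$ is the number of weights of $M_\Pi$ at $F_b$ on which $\pi$ takes the value $\pi(a-b)$. By Lemma~\ref{proj}(1),
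\begin{equation}\label{transport}
\beta(b)=\beta(q)\quad\text{whenever}\quad\pi(b)=\pi(q).
\end{equation}

Let $E$ and $E'$ be distinct edges at $a$. Choose $\pi_E,\pi_{E'}\in\ft$ whose minima on $\phi(M_\Pi)$ are attained exactly on $E$ and on $E'$, respectively. Fix $q\in\cP\cap E'$ with $q\neq a$. For $b\in\cP\cap E$ with $b\neq a$, put
$$\pi=\pi_{E'}(b-a)\,\pi_E+\pi_E(q-a)\,\pi_{E'}.$$
Then $a$ is the unique minimum of $\pi$, and $\pi(b)=\pi(q)$. By \eqref{transport}, $\beta(b)=\beta(q)$. Hence $\beta$ is constant on $\cP\cap E\smallsetminus\{a\}$.

Let $b_1$ be the point of this set nearest to $a$. For a suitable small perturbation of $\pi_E$, the points $a$ and $b_1$ are the lowest and the second lowest points of $\cP\cap\Pi$. Since $d_{m_a}(M_\Pi)=1$, Lemma~\ref{degree}(1) gives $\beta(b_1)=m_a$. So $\beta$ equals $m_a$ at the far end of $E$ as well. Now apply Proposition~\ref{line}.
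\end{proof}

\section{The weights at a vertex}\label{vertex}

From now on, we assume that $\dim T\geq3$.

Fix a vertex $a$ of $\Delta$, and choose an affine hyperplane which crosses every ray at $a$. We identify the rays at $a$ with the finite set $\cR$ of crossing points. Since $\dim\Delta\geq3$, the set $\cR$ is not collinear.

A straight line through two points of $\cR$ corresponds to a plane $\Pi$ through $a$. The two extreme points of $\cR$ on this straight line correspond to the two edges of $\phi(M_\Pi)$ at $a$.

\begin{lemma}\label{exists}
There is a regular ray at $a$.
\end{lemma}

\begin{proof}
If $m_a=1$, then $d_{m_a}(M)=1$, and we apply Proposition~\ref{edges} with $\Pi=\ft^*$.

Assume that $m_a\geq2$. The Sylvester--Gallai theorem says that a finite noncollinear set in a real affine space determines a straight line containing exactly two of its points \cite{BM}. So there is a plane $\Pi$ which contains exactly two rays at $a$. Then $\phi(M_\Pi)$ is a triangle with vertices $a$, $p$ and $q$, and the line $\Lambda$ through $p$ and $q$ contains no other point of $\cP$.

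By Proposition~\ref{edges}, applied at $p$ or at $q$, it is enough to show that $d_{m_p}(M_\Pi)=1$ or $d_{m_q}(M_\Pi)=1$. By Lemma~\ref{degree}(2), $d_1(F_a)=d_1(M)=1$, and so $d_1(M_\Pi)=1$. Hence we are done if $m_q=1$.

Assume that $m_q\geq2$. Then Lemma~\ref{degree}(2) gives $d_1(F_q)=1$, and so $d_1(M_\Lambda)=1$. The manifold $M_\Lambda$ has a Hamiltonian circle action with exactly two fixed components, whose dimensions add up to $\dim M_\Lambda-2$. By \cite[Theorem 1]{LT}, the integral cohomology ring of such a manifold is that of a projective space or of an odd dimensional quadric. Hence $d_{m_p}(M_\Lambda)\leq2$. If this number is $1$, we are done.

Suppose that it is $2$. By Lemma~\ref{degree}(1), the weight $(p-q)/2$ has multiplicity one at $F_q$. Let $p'\neq p$ be the point of $\cP$ nearest to $p$ on the side joining $a$ and $p$. Let $\Lambda'$ be the line through $p'$ and $q$. Then $p$ is the only point of $\cP\cap\Pi$ on its side of $\Lambda'$. So at $F_q$ and at $F_{p'}$, every weight of $M_\Pi$ which points to that side points toward $p$.

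Split the normal bundle of $M_{\Lambda'}$ in $M_\Pi$ according to the weights of the subtorus fixing $M_{\Lambda'}$. One summand is a line bundle $L$ with weight $(p-q)/2$ at $F_q$. Its weight at $F_{p'}$ points toward $p$, and is congruent to $(p-q)/2$ modulo $\R(p'-q)$. So it is $(p-p')/2$.

Write $c_1^T(L)=\kappa\xt+v$, with $\kappa\in\R$ and $v\in\ft^*$. Comparing the two weights, we get $\kappa=\frac12$. Thus $x=2c_1(L)$ on $M_{\Lambda'}\supset F_q$. This contradicts $d_1(F_q)=1$.
\end{proof}

\begin{proposition}\label{one}
At most one ray at $a$ is irregular.
\end{proposition}

\begin{proof}
Suppose that a plane $\Pi$ contains a regular ray at $a$, and let $\Lambda$ be the line of that ray. By Proposition~\ref{line}, $d_{m_a}(M_\Lambda)=1$, and so $d_{m_a}(M_\Pi)=1$. Proposition~\ref{edges} now gives the following.

\smallskip
\noindent $(*)$ {\it If a straight line contains a regular point of $\cR$, then the extreme points of $\cR$ on it are regular.}
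\smallskip

By Lemma~\ref{exists} and $(*)$, all the vertices of the convex hull of $\cR$ are regular.

Suppose that $s$ and $s'$ are distinct irregular points of $\cR$. Some vertex of the convex hull of $\cR$ is not collinear with them. We work in the affine $2$-plane spanned by this vertex, $s$ and $s'$, with coordinates such that $s=(0,0)$ and $s'=(1,0)$.

Consider the nonhorizontal straight lines which pass through $s$ or $s'$ and contain a regular point. They form a finite nonempty set. By $(*)$, each of them contains regular points both above and below the horizontal axis. Each has a direction vector of the form $(\sigma,1)$. Choose one for which $\sigma$ is largest.

If it passes through $s'$, then it contains a regular point $o=s'+t(\sigma,1)$ with $t>0$. The straight line through $s$ and $o$ has direction $(\sigma+1/t,1)$. If it passes through $s$, then it contains a regular point $o=-t(\sigma,1)$ with $t>0$. The straight line through $o$ and $s'$ again has direction $(\sigma+1/t,1)$. Both cases contradict the choice of $\sigma$.
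\end{proof}

\section{From the vertices to all the weights}\label{all}

We regard multisets as formal sums, and write $[v]$ for one copy of $v$.

\begin{proposition}\label{weights}
There is an integer $\epsilon\geq0$ such that, after translating $\phi$,
\begin{equation}\label{W}
W_a=V_a-\epsilon\,[-2a]+\epsilon\,[-a]\quad\text{for all } a\in\cP.
\end{equation}
If $\epsilon>0$, then $\cP=-\cP$, and $m_a\geq\epsilon$ for all $a\neq0$.
\end{proposition}

\begin{proof}
First suppose that all the rays at some vertex $a$ are regular. By Proposition~\ref{line}, every line through $a$ is regular. By Lemma~\ref{proj}(2), every other ray is regular too. So \eqref{W} holds with $\epsilon=0$.

By Proposition~\ref{one}, we may now assume that each vertex has exactly one irregular ray.

\smallskip
\noindent{\bf Step 1.} {\it After translating $\phi$, each $b\neq0$ in $\cP$ has exactly one irregular ray, the one through $0$. If $0\in\cP$, it has none.}

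Write $\xi_b=\xi_b^{\ft^*}$. By Lemma~\ref{defect}(4), $\xi_b=v-\epsilon b$ for some $v\in\ft^*$ and $\epsilon\in\R$. At each vertex $a$, the vector $\xi_a$ is nonzero and points along the irregular ray, hence into $\Delta$.

Fix an inner product on $\ft^*$. The vector field $z\mapsto v-\epsilon z$ is the gradient of $\langle v,z\rangle-\frac\epsilon2|z|^2$. If $\epsilon\leq0$, this function is convex, so it attains its maximum on $\Delta$ at a vertex. The gradient cannot be nonzero and point into $\Delta$ there. Hence $\epsilon>0$, and we translate $\phi$ so that $\xi_b=-\epsilon b$ for all $b\in\cP$. The irregular ray at each vertex then passes through $0$.

Let $\rho$ be an irregular ray at any $b\in\cP$, and let $\Lambda$ be its line. Take a vertex $a\notin\Lambda$. Let $H$ be the open half-plane which contains $\rho$ and is bounded by the line through $a$ and $b$. By Lemma~\ref{proj}(2), $H$ contains the irregular ray at $a$, and so $0\in H$. Since $\dim\Delta\geq3$, two such vertices span different planes with $\Lambda$. Hence $0\in\Lambda\cap H=\rho$. Since $\xi_b\neq0$ for $b\neq0$, the claim follows.

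\smallskip
\noindent{\bf Step 2.} {\it The weights on the irregular rays.}

By Step 1, for $b\neq0$ we can write
$$V_b-W_b=\sum_{\theta>0}\nu_\theta(b)\,[-\theta b],$$
where the $\nu_\theta(b)$ are integers, almost all zero.

Let $a,b\in\cP$ be linearly independent. The line through them misses $0$, so it is regular. By Proposition~\ref{line} and Lemma~\ref{proj}(1), $V_a-W_a$ and $V_b-W_b$ have the same image in $\Gamma/\Z(b-a)$. Modulo $\R(b-a)$, the vectors $\theta a$ and $\theta'b$ agree only when $\theta=\theta'$. Hence $\nu_\theta(a)=\nu_\theta(b)$. Moreover, if this number is nonzero, then $\theta(b-a)\in\Z(b-a)$. Therefore $\nu_\theta=\nu_\theta(b)$ does not depend on $b$, and it vanishes unless $\theta\in\N$.

If $\nu_\theta>0$, then $(1-\theta)b\in\cP$ for each $b\neq0$ in $\cP$. Taking $b$ of maximal length, we get $\theta\leq2$. So $\nu_\theta\leq0$ for $\theta\geq3$. If $\nu_\theta<0$ for some $\theta\geq3$, then $\delta_b(-\theta b)=\sum_j\nu_{j\theta}<0$, contrary to Lemma~\ref{defect}(2).

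Thus only $\nu_1$ and $\nu_2$ can be nonzero, and $\nu_1=-\nu_2$ by Lemma~\ref{defect}(1). Then $\xi_b=-\nu_2b$, so $\nu_2=\epsilon$. This proves \eqref{W}. It also shows that $-2b$ occurs at least $\epsilon$ times in $V_b$, which gives the last claim.
\end{proof}

\section{From the weights to $c(M)$ and to the ring $H^*(M;\Z)$}\label{ring}

We keep the normalization of Proposition~\ref{weights}. On a fixed component $F_a$, we write $h=x|_{F_a}$, so that $\xt|_{F_a}=h-a$. The even cohomology of $F_a$ is $\R[h]/(h^{m_a})$. Let $N_w\to F_a$ be the summand of the normal bundle with weight $w$.

\begin{lemma}\label{normal}
If $b\in\cP$ lies on a regular ray at $a$, then $c(N_{b-a})=(1+h)^{m_b}$.
\end{lemma}

\begin{proof}
Put $u=b-a$ and $B=\{p\in\cP\mid p-a\in\N u\}$. Let $C$ be the component of $M^{\ker u}$ which contains $F_a$. Choose a circle in $T$ on which $u$ is negative. The class $\prod_{p\in B}(\xt+p)^{m_p}$ vanishes on all the fixed components of $C$ below $F_a$. By Lemma~\ref{morse}(1), $\prod_{p\in B}(h+p-a)^{m_p}$ is a multiple of $\prod_{p\in B}e^{S^1}(N_{p-a})$.

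Since the ray is regular, these two classes have the same degree and the same restriction to a point. So they are equal. The Euler classes are not zero divisors. Descending induction on $|b-a|$ therefore gives $e^{S^1}(N_{b-a})=(h+b-a)^{m_b}$, which is the claim.
\end{proof}

\begin{proposition}\label{chern}
The equivariant Chern character of $M$ is
\begin{equation}\label{ch}
\ch^T(TM)=\sum_{b\in\cP}m_b\,e^{\xt+b}-1+\epsilon\big(e^{\xt}-e^{2\xt}\big).
\end{equation}
Moreover, $\epsilon\leq1$. If $\epsilon=1$, then $m_a=m_{-a}$ for all $a$.
\end{proposition}

\begin{proof}
Let $\Theta$ be the part of degree $2j$ of the difference of the two sides of \eqref{ch}. The even part of $H^*_T(M)$ is generated by $\xt$ as an $S$-algebra, so $\Theta=Q(\xt)$ for some $Q\in S[X]$. By \eqref{W}, $\Theta$ vanishes at every fixed point. That is, $Q(-b)=0$ for all $b\in\cP$.

Fix $a\in\cP$. Put $\ell=a$ if $\epsilon>0$, and $\ell=0$ otherwise. By Lemma~\ref{normal}, the contributions of the regular rays to $\Theta|_{F_a}$ cancel. The remaining terms involve only weights in $\R\ell$. So $\Theta|_{F_a}$ is a homogeneous polynomial in $h$ and $\ell$.

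Suppose that $\Theta|_{F_a}\neq0$. Let $\gamma h^i\ell^{j-i}$ be its nonzero term with the smallest $i$, so that $i<m_a$. The restriction $\Theta|_{F_a}$ is the Taylor expansion of $Q$ at $X=-a$, truncated at order $m_a$. Hence
$$Q(X)=(X+a)^iA(X),\qquad A(-a)=\gamma\,\ell^{j-i}\neq0.$$
Choose $b\in\cP$ with $b-a\notin\R\ell$. Then $A(-b)=0$, and so $b-a$ divides $A(-a)$ in $S$. This is impossible. Thus $\Theta$ vanishes on each $F_a$, and \eqref{ch} follows.

Now let $\epsilon>0$ and $a\neq0$, and put $m=m_{-a}$. The bundle $N_{-2a}\to F_a$ has rank $m-\epsilon$, which may be zero. Restrict \eqref{ch} to $F_a$ and compare the coefficients of $e^{-2a}$. We get $\ch(N_{-2a})=me^h-\epsilon e^{2h}$, that is,
$$c(N_{-2a})=\frac{(1+h)^m}{(1+2h)^\epsilon}=2^{-m}\sum_{l=0}^m\binom ml(1+2h)^{l-\epsilon}.$$
Let $i>m-\epsilon$. The terms with $l\geq\epsilon$ do not contain $h^i$. In each term with $l<\epsilon$, the coefficient of $h^i$ is nonzero and has sign $(-1)^i$. So $c_i(N_{-2a})$ is a nonzero multiple of $h^i$. Since $i$ exceeds the rank, $h^i=0$.

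Taking $i=m-\epsilon+1$, we get $m_a\leq m_{-a}-\epsilon+1$. The same inequality holds with $a$ and $-a$ exchanged. Hence $\epsilon=1$ and $m_a=m_{-a}$.
\end{proof}

\begin{lemma}\label{integral}
Assume that $a\in\cP$ is not a center of symmetry of $\Delta$. Then $H^*(F_a;\Z)=\Z[h]/(h^{m_a})$.
\end{lemma}

\begin{proof}
We first find a vertex $b$ such that $2a-b\notin\Delta$ and the line through $a$ and $b$ is regular. If $\epsilon=0$, every line is regular, and such a vertex exists by assumption.

If $\epsilon=1$, then $\Delta=-\Delta$ and $a\neq0$. Take a nonzero $\pi_0\in\ft$ with $\pi_0(a)=0$, and perturb it slightly to a generic $\pi$ with $\pi(a)>0$. The vertex $b$ which minimizes $\pi$ also minimizes $\pi_0$, so $b\notin\R a$. Hence the line through $a$ and $b$ misses $0$, and is regular. Moreover, $\pi(2a-b)>-\pi(b)=\max_\Delta\pi$.

Put $u=b-a$ and $m=m_a$. Let $C$ be the component of $M^{\ker u}$ which contains $F_a$ and $F_b$, with its action of the circle $G=T/\ker u$. Since $a-u\notin\Delta$, the minimum of $C$ is $F_a$, and the next fixed component is $F_b$. There are $m$ negative weights at $F_b$, all equal to $-1$.

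Take a small sphere in the negative normal space at a point of $F_b$. The gradient flow maps it to $F_a$ by a $G$-invariant map, which descends to a map $g\colon\CP^{m-1}\to F_a$. Regard $\xt+a$ as a class in $H^2_G(C)$. It restricts to $h$ on $F_a$, and to the generator $-u$ of $H^2(BG;\Z)$ at the chosen point of $F_b$. So $g^*h$ generates $H^2(\CP^{m-1};\Z)$.

It follows that $\deg g\cdot\int_{F_a}h^{m-1}=\pm1$. Hence $g$ has degree $\pm1$, and $g^*$ is injective on integral cohomology. It is also surjective, since its image contains $g^*h$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and \ref{data}]
By Propositions~\ref{weights} and \ref{chern}, the weights and $c^T(M)$ are as in Theorem~\ref{data}(1) if $\epsilon=0$, and as in Theorem~\ref{data}(2) if $\epsilon=1$. Restricting to ordinary cohomology, we get the two formulas for $c(M)$.

Let $a$ be a vertex of $\Delta$. The class
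$$(\xt+a)^{m_a-1}\prod_{b\neq a}(\xt+b)^{m_b}$$
extends $x^n$, and vanishes on all the fixed components other than $F_a$. By the localization formula, \eqref{W} and Lemma~\ref{integral},
$$\int_Mx^n=\frac{\prod_{v\in V_a}v}{\prod_{w\in W_a}w}\int_{F_a}h^{m_a-1}=2^\epsilon.$$

So $M$ has the Chern numbers of $\CP^n$ if $\epsilon=0$, and those of the $n$-dimensional complex quadric if $\epsilon=1$. In particular, $\chi(M)=n+1$, unless $\epsilon=1$ and $n$ is even, in which case $\chi(M)=n+2$. On the other hand, $\chi(M)=n+1-\sum_ib_{2i+1}(M)$. Hence the odd Betti numbers vanish, and $n$ is odd when $\epsilon=1$.

Write $d_j=d_j(M)$. Modulo torsion, $x^j/d_j$ generates $H^{2j}(M;\Z)$. So $d_j$ divides $d_{j+1}$, and Poincar\'e duality gives $d_jd_{n-j}=2^\epsilon$. If $\epsilon=0$, all the $d_j$ equal $1$. If $\epsilon=1$, then $d_j=1$ for $j<n/2$ and $d_j=2$ for $j>n/2$. These are the rings in (A) and (B).

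Finally, assume that no fixed component of dimension at least $4$ lies over a center of symmetry of $\Delta$. A fixed surface is a sphere, since the odd Betti numbers of $M$ vanish. Together with Lemma~\ref{integral}, this shows that $H^*(M^T;\Z)$ is free and concentrated in even degrees. By Morse--Bott theory, the same holds for $H^*(M;\Z)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{alg}]
Embed $X$ equivariantly in a projective space. The compact torus $(S^1)^3$ acts in a Hamiltonian way with respect to the restriction of an invariant Fubini--Study form. Since $b_2(X)=1$, the class $x$ is the first Chern class of an ample line bundle. By Theorem~\ref{main}, either $c_1(X)=(n+1)x$, or $n$ is odd and $c_1(X)=nx$. By the theorem of Kobayashi and Ochiai \cite{KO}, $X$ is a projective space in the first case and a quadric in the second.
\end{proof}

\end{document}
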